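\documentclass{amsart}
\usepackage{amssymb}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\g{\mathfrak g}
\newcommand\ft{\mathfrak t}
\newcommand\fl{\mathfrak l}
\newcommand\fm{\mathfrak m}
\newcommand\fz{\mathfrak z}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\cU{\mathcal U}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\bs{\mathbf s}
\newcommand\bth{{\bar\theta}}
\newcommand\la{\lambda}
\newcommand\ip[1]{\langle #1\rangle}
\newcommand\im{\operatorname{Im}}
\newcommand\re{\operatorname{Re}}
\newcommand\ad{\operatorname{ad}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\spec{\operatorname{spec}}
\newcommand\Dom{\operatorname{Dom}}
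\newcommand\SU{\operatorname{SU}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\title[Analytic continuation of the BFSS resolvent]
{Analytic continuation of the resolvent\\ of the BFSS Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be the Hamiltonian of maximally supersymmetric matrix quantum mechanics with any compact semisimple gauge group; for $\SU(N)$ this is the BFSS model. We show that $(H-E)^{-1}$ extends meromorphically past the continuous spectrum, through any angle less than $\pi/3$, with ramification only at zero and at the poles belonging to smaller gauge groups. In such a sector neither resonances nor embedded eigenvalues accumulate at zero energy. The proof is by complex scaling and induction on the rank.
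\end{abstract}

\maketitle

\section{Introduction}

The unstable states of a quantum system are described by the poles which its resolvent acquires when it is continued through the spectrum. For this description to make sense one must know that the continuation exists. We consider this question for the matrix quantum mechanics which arises as a regularization of the supermembrane \cite{dWHN}, and which Banks, Fischler, Shenker and Susskind proposed as a definition of M-theory \cite{BFSS}. Let $G$ be a compact connected semisimple group with Lie algebra $\g$; the BFSS model, with its centre of mass removed, is the case $G=\SU(N)$. The Hamiltonian is
\[
H=-\Delta+\sum_{i<j}|[X_i,X_j]|^2+F(X),\qquad X=(X_1,\dots,X_9)\in\g\otimes\R^9,
\]
acting on gauge invariant spinor-valued functions. Here $F$ is a Hermitian matrix which is linear in $X$. The quartic potential vanishes along the `valleys' of commuting tuples, where $F$ exactly cancels the transverse zero point energy. As a result the spectrum is $[0,\infty)$ \cite{dWLN}.

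A good deal has been learned recently about real energies. According to the preprints \cite{OA1} and \cite{OA2}, the kernel of $H$ is one-dimensional for $\SU(N)$, and for $\SU(2)$ there are infinitely many positive eigenvalues. Qi \cite{Qi1} has proved asymptotic completeness and the absence of singular continuous spectrum for $\SU(N)$; see also \cite{Qi2}, and \cite{BL} for a numerical study of $\SU(2)$. The model is also expected to have metastable states, dual to black hole microstates, and Lin and Yin \cite{LY} single out the problem of describing these within the quantum mechanics. They have been computed numerically in simpler models with valleys \cite{BRY}. To our knowledge, however, the resolvent $R(E)=(H-E)^{-1}$ has not been shown to continue, even for $\SU(2)$. Our first result supplies this continuation, and with it a definition of the resonances. It involves a dense space $\cA$ of entire functions, defined in \S4.2, which contains the invariant polynomials multiplied by Gaussians.

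\begin{thm}\label{thm:main}
Let $0<\beta<\pi/6$. There are countable subsets $\cT_\beta$ and $\cP_\beta=\cP_\beta(G)$ of the closed sector $-2\beta\le\arg E\le0$ with the following properties.
\begin{enumerate}
\item The set $\cY_\beta=\C\setminus(\cT_\beta+e^{-2i\beta}[0,\infty))$ is open and connected. The operator $R(E):L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically from $\im E>0$ to $\cY_\beta$, with poles of finite rank. So do the functions $\ip{R(E)f,g}$, $f,g\in\cA$.
\item The set of all poles which occur in \textup{(i)} is $\cP_\beta$. It is discrete in $\cY_\beta$, and its real points are the eigenvalues of $H$ outside $\cT_\beta$.
\item $\cT_\beta$ consists of $0$ and the points of $\cP_\beta([L,L])$, where $L$ runs over the nonabelian proper Levi subgroups of $G$.
\end{enumerate}
\end{thm}

For $\SU(N)$ the groups in (iii) are the products $\SU(N_1)\times\dots\times\SU(N_k)$, $k\ge2$, $\sum N_j=N$. As $\beta$ varies the cuts turn about their endpoints, and the domains $\cY_\beta$ sweep out a Riemann surface.

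The theorem leaves open whether poles accumulate at the ramification points. The most important of these is $E=0$, the threshold of all the supergraviton channels. There we have a complete answer.

\begin{thm}\label{thm:zero}
For every $\alpha<\pi/3$ there is an $\epsilon>0$ such that the continuation of $R(E)$ is holomorphic on the part
\[
0<|E|<\epsilon,\qquad-\alpha<\arg E<2\pi+\alpha
\]
of the logarithmic plane. If $\Pi$ is the orthogonal projection onto $\ker H$ and $f,g\in\cA$, then on this set
\[
\ip{R(E)f,g}=-E^{-1}\ip{\Pi f,g}+O(1).
\]
In particular, $H$ has no eigenvalue in $(0,\epsilon)$.
\end{thm}

This structure, a pole accompanied by a cut whose contribution stays bounded, is the one which Herderschee and Maldacena \cite{HM} argue for on physical grounds in their derivation of soft theorems. We establish it for the resolvent; we do not treat the continuation of scattering amplitudes.

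The last assertion of Theorem~\ref{thm:zero} bears on the particle content of the model. The theorem of \cite{Qi1} states that for $\SU(N)$ the incoming and outgoing wave operators both have range equal to the continuous subspace, provided that each block of a partition of $N$ may occupy any of its bound states. The supergravitons of \cite{BFSS} are the blocks in bound states of zero energy, and by \cite{OA2} there are others. A channel which contains one of these others is closed below the corresponding eigenvalue. Applying Theorem~\ref{thm:zero} to $\SU(n)$, $2\le n\le N$, we therefore obtain the following from \cite{Qi1}.

\begin{cor}
For every $N\ge2$ there is an $E_N>0$ such that the multi-supergraviton scattering states, incoming or outgoing, span the spectral subspace of $H$ for $(0,E_N)$. At these energies the supergraviton scattering operator is unitary by itself.
\end{cor}

The two theorems do not depend on any of the preprints just quoted.

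Our method comes from the work of Mazzeo and Vasy \cite{MV} on the Laplacian of a noncompact symmetric space, which in turn adapts that of Aguilar, Balslev and Combes \cite{AC}, \cite{BC}. They regard the intersections of root hyperplanes as the collision planes of a many-body problem. In a conic neighbourhood of each plane they compare the complex scaled operator with the sum of a flat operator and one of lower rank, and they argue by induction. The valleys of $H$ are stratified by the same root data, and we follow the same plan.

Two features of $H$ require new arguments. First, the cancellation along the valleys is between terms of size $|X|$, and the transverse ground state on which it takes place changes under scaling. The scaled operators are therefore not controlled by $H$, and the usual theory of analytic families is unavailable. We work with the supercharge, whose transverse part has an exact zero mode throughout a conic neighbourhood of each stratum, even over noncommuting matrices. Second, the scaled transverse oscillator is far from normal \cite{Dav}, and its real part has negative spectrum of size $|X|$. We recover coercivity with a multiplier obtained from Lyapunov's equation. This works as long as the scaled ground state is square integrable, which accounts for the angle $\pi/3$.

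For Theorem~\ref{thm:zero} we combine complex scaling with a rescaling and compactness argument of a familiar kind, cf.\ \cite{LS}. Once the continuum has been rotated away, small positive eigenvalues and small resonances are governed by the same elliptic problem, whose large scale limit is a family of free Dirac operators in dimensions at least nine. That the limit is free rests on the cancellation of a term of order $|X|^{-1}$. At generic points of the valleys this cancellation is known from the formal expansions in \cite{HS}, \cite{FGHHY} and \cite{LY}; we need it on every stratum and for complex scaling parameters. For $N$-body Schr\"odinger operators, Perry \cite{Per} showed by a different method that eigenvalues do not accumulate at a threshold from above.

\section{The supercharge and the geometry of the valleys}

In this section we fix notation and describe the operators which model the supercharge along each valley and transverse to it.

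\subsection{The supercharge}
For the moment $G$ may be any compact connected group, with an invariant inner product on $\g$. Put $\cX=\g\otimes\R^9$, $r=|X|$ and $\ip r=(1+r^2)^{1/2}$. Let $\gamma^1,\dots,\gamma^9$ be anticommuting real symmetric involutions of $\R^{16}$, and write $\gamma(a)=\sum a_i\gamma^i$. Let $S=S(\g)$ be the irreducible graded complex Clifford module of $\g\otimes\R^{16}$, with self-adjoint generators $\psi(v)$, $\psi(v)^2=|v|^2$. For a skew map $M$ set
\[
\sigma(M)=\tfrac14\sum_v\psi(Mv)\psi(v),
\]
the sum being over an orthonormal basis. The operators $\sigma(\xi)=\sigma(\ad\xi\otimes1)$, $\xi\in\g$, generate the natural action of $G$ on $S\cong\Lambda(\g\otimes\C^8)$. We set
\[
\cH=L^2(\cX;S)^G,\qquad\cD=C_c^\infty(\cX;S)^G .
\]
Thus $\cD$ is annihilated by $\cG(\xi)=\ip{[\xi,X],\nabla}-\sigma(\xi)$. All functions and cutoffs on $\cX$ are invariant unless we say otherwise, and Hermitian products are linear in the first variable.

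Fix a unit vector $\bs\in\R^{16}$, put $n_i=\ip{\bs,\gamma^i\bs}$, and define
\begin{gather*}
c(Y)=\sum_i\psi(Y_i\otimes\gamma^i\bs),\qquad D=-ic(\nabla),\qquad
W(X)=\sum_{i<j}\psi([X_i,X_j]\otimes\gamma^i\gamma^j\bs),\\
V(X)=\sum_{i<j}|[X_i,X_j]|^2,\qquad F(X)=2i\sigma\Big(\sum_i\ad X_i\otimes\gamma^i\Big).
\end{gather*}
The supercharge is $Q=D+W$. The supersymmetry algebra \cite{dWHN}, \cite{FGHHY}, separated according to homogeneity, says that
\begin{equation}\label{eq:susy}
D^2=-\Delta,\qquad W^2=V,\qquad DW+WD=F+2i\cG(n\cdot X).
\end{equation}

Conjugating $Q$ by a dilation gives
\[
Q_\theta=e^{-\theta}D+e^{2\theta}W,
\]
and we consider this operator for $\theta$ in the strip $\cS=\{|\im\theta|<\pi/6\}$. \emph{Throughout the paper, constants and neighbourhoods are uniform for $\theta$ in compact subsets of $\cS$.} We give $Q_\theta$ its maximal domain in $\cH$. It is elliptic, and $[Q_\theta,\chi]=-ie^{-\theta}c(\nabla\chi)$. Cutting off at large radii therefore shows that $\cD$ is a core and that $Q_\theta^*=Q_\bth$. Put $H_\theta=Q_\theta^2$. Then $H=H_0$ is the Friedrichs extension of $-\Delta+V+F$ from $\cD$. Since $Q_\theta$ is odd, its spectrum is symmetric about $0$, and $H_\theta-\la^2$ is invertible exactly when $Q_\theta-\la$ is.

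\subsection{Geometry of the valleys}
From now on $G$ is semisimple. Fix a maximal torus $T$, with Lie algebra $\ft$. The zero set of $V$ is $\cC=G\cdot(\ft\otimes\R^9)$. The stabilizer of a point of $\ft\otimes\R^9$ is the centralizer of a subtorus of $T$, hence is connected. The finitely many groups $L$ arising in this way are the Levi subgroups. If $\fz$ is the centre of the Lie algebra $\fl$ of $L$, put
\[
\cX_L=\fl\otimes\R^9,\qquad Z_L=\fz\otimes\R^9,
\]
and let $Z_L^{\rm reg}$ be the set of points of $Z_L$ with stabilizer exactly $L$. Its complement in $Z_L$ is a finite union of subspaces of codimension at least $9$, and
\[
\cC\setminus\{0\}=\bigcup_{L\ne G}G\cdot Z_L^{\rm reg}.
\]
We write points of $\cX_L$ as $b=z+x$, with $z\in Z_L$ and $x\in[\fl,\fl]\otimes\R^9$. For $\SU(N)$, $L$ is a group of block diagonal matrices, $z$ lists the centres of the blocks, and $x$ consists of their internal variables.

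The orthocomplement $\fm$ of $\fl$ is the sum of the real root planes $\fm_\alpha$ over the positive roots $\alpha$ which do not vanish on $\fz$. On $\fm_\alpha$ we have $\ad h=\alpha(h)I$ for $h\in\ft$, where $I$ is a complex structure. Identifying $\ft$ with its dual, $[\xi,I\xi]=\alpha$ for unit vectors $\xi\in\fm_\alpha$. For $b$ in a conic neighbourhood of $Z_L^{\rm reg}$ the map
\[
C_b:\fm\to\fm\otimes\R^9,\qquad C_b\xi=[\xi,b],
\]
is injective. Let $N_b=\ker C_b^*$, and let $P_b$ be the orthogonal projection onto $N_b$. At $z\in Z_L^{\rm reg}$ the vectors $\alpha(z)\in\R^9$ are nonzero, and
\[
C_z\xi=-I\xi\otimes\alpha(z)\quad(\xi\in\fm_\alpha),\qquad N_z=\bigoplus_\alpha\fm_\alpha\otimes\alpha(z)^\perp .
\]
The quadratic part of $V(z+y)$, $y\in N_z$, is the positive definite form $V_z(y)=\sum|\alpha(z)|^2|y_\alpha|^2$. When $b'$ is close to $b$ we identify $N_{b'}$ with $N_b$ by the orthogonal factor in the polar decomposition of $P_b|_{N_{b'}}$.

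Let $z_0\in Z_L^{\rm reg}$, $|z_0|=1$. By a \emph{patch of scale $\rho$} we mean a set
\[
\cU=\{\Ad_g(b+y):\ g\in G,\ |b-\rho z_0|<\eta\rho,\ y\in N_b,\ |y|<\eta\rho\},
\]
where $\eta$ is small, depending on $z_0$ but not on $\rho$. The points $b+y$ form the \emph{slice}. Since $\cX=\operatorname{Ran}C_{z_0}\oplus\cX_L\oplus N_{z_0}$, the tubular neighbourhood theorem for the orbit $G\cdot z_0$ identifies $\cU$ with $G\times_L(\text{slice})$. We take $\eta$ so small that this also holds with $2\eta$ in its place. Invariant functions on $\cU$ are then the same as $L$-invariant functions on the slice, and Lebesgue measure becomes
\begin{equation}\label{eq:measure}
\delta(b)\big(1+O(|y|/\rho)\big)\,db\,dy,\qquad\delta(b)=\operatorname{vol}(G/L)\det(C_b^*C_b)^{1/2}.
\end{equation}
The second factor is a smooth function of $(b/\rho,y/\rho)$. For $b\in\ft\otimes\R^9$, $\delta(b)$ is a constant multiple of $\prod_\alpha|\alpha(b)|^2$.

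\subsection{Subsystems}
A subscript $L$ will mark the objects of \S2.1 formed with the group $L$, and a superscript $L$ those formed with $[L,L]$. Then
\begin{equation}\label{eq:product}
\cH_L=L^2(Z_L;S(\fz))\otimes\cH^L,\qquad Q_{L,\theta}=e^{-\theta}D_z+Q^L_\theta,
\end{equation}
where $D_z$ is the flat Dirac operator on $Z_L$ and the two summands anticommute. If $L\ne G$, then $[L,L]$ has smaller rank than $G$, and its Levi subgroups correspond to those of $G$ which lie in $L$. For $L=T$ we have $\cH^T=\C$ and $Q_\theta^T=0$. This trivial case starts all of our inductions.

\subsection{The transverse oscillator}
Write $S=S(\fl)\otimes S(\fm)$. The generators from $\fl$ act on the first factor, and those from $\fm$ act on the second, multiplied by the grading of the first. Since $W$ is quadratic,
\[
W(b+y)=W(b)+W'(b)y+W(y),
\]
and the middle term involves only generators from $\fm$. The transverse supercharge is
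\[
q_\theta(b)=-ie^{-\theta}c(\nabla_y)+e^{2\theta}W'(b)y\quad\text{on }L^2(N_b;S(\fm)).
\]
For $b=z+x$, the element $n\cdot z$ is central in $\fl$. Hence $\cG(n\cdot z)$ acts on this space and commutes with $q_\theta(b)$. Set
\[
K_\theta(b)=e^{-\theta}q_\theta(b)^2-2i\cG(n\cdot z).
\]
The substitution $y\mapsto\rho^{1/2}y$ makes $K_\theta(\rho b)$ unitarily equivalent to $\rho K_\theta(b)$. Linearizing \eqref{eq:susy} at $z$, and applying the result to functions which are constant along $\operatorname{Ran}C_z$, gives
\begin{equation}\label{eq:K}
K_\theta(z)=-e^{-3\theta}\Delta_y+e^{3\theta}V_z(y)+F(z).
\end{equation}

For $a\in\R^9\setminus\{0\}$, the map $\mathcal J=I\otimes\gamma(a/|a|)$ is an orthogonal complex structure on $\fm_\alpha\otimes\R^{16}$. Let $\omega_\alpha(a)\in S(\fm_\alpha)$ be its unit vacuum vector. It satisfies $\psi(\mathcal Jv)\omega_\alpha=-i\psi(v)\omega_\alpha$, and so
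\begin{equation}\label{eq:twopoint}
\ip{\psi(v)\psi(v')\omega_\alpha,\omega_\alpha}=\ip{v,v'}+i\ip{v,\mathcal Jv'}.
\end{equation}
The stabilizer $\operatorname{Spin}(8)$ of $a$ has no nontrivial characters, so we may choose $\omega_\alpha$ to be a $\operatorname{Spin}(9)$-equivariant function of $a/|a|$. Since $S^8$ has no nonzero invariant one-form,
\begin{equation}\label{eq:berry}
\ip{d\omega_\alpha,\omega_\alpha}=0.
\end{equation}

\begin{lemma}\label{lem:osc}
For $z\in Z_L^{\rm reg}$ and $\theta\in\cS$, the operator $K_\theta(z)$ is m-sectorial with compact resolvent. Its eigenvalues are positive, apart from an algebraically simple eigenvalue $0$ with the $L$-invariant eigenvector
\[
\Omega_{z,\theta}(y)=\bigotimes_\alpha\big(e^{3\theta}|\alpha(z)|/\pi\big)^4
\exp\big(-\tfrac12e^{3\theta}|\alpha(z)||y_\alpha|^2\big)\,\omega_\alpha(\alpha(z)).
\]
Moreover $\ip{\Omega_{z,\theta},\Omega_{z,\bth}}=1$, and $\|\Omega_{z,\theta}\|$ is independent of $z$.
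\end{lemma}

\begin{proof}
Since $\re e^{\pm3\theta}>0$, the forms of the operators \eqref{eq:K} are a holomorphic sectorial family with a fixed, compactly embedded domain. Real translations of $\theta$ act by unitary equivalences. By analytic perturbation theory \cite[Chapter VII]{Kato}, the eigenvalues and their multiplicities are thus independent of $\theta$. At $\theta=0$, each root contributes sixteen oscillators with total ground energy $16|\alpha(z)|$. On $S(\fm_\alpha)$ we have $F(z)=2i|\alpha(z)|\sigma(\mathcal J)$, whose lowest eigenvalue $-16|\alpha(z)|$ is simple and is attained at $\omega_\alpha$. The formulas now follow by direct calculation. Finally, $L$ acts on $\Omega_{z,\theta}$ by a character. For $h\in\ft$, \eqref{eq:twopoint} shows that $\ip{\sigma(h)\omega_\alpha,\omega_\alpha}$ is a multiple of $\operatorname{tr}\gamma(\alpha(z))=0$. So this character is trivial on $T$, hence on $L$.
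\end{proof}

The zero mode survives when $z$ is replaced by a nearby tuple, commuting or not.

\begin{lemma}\label{lem:mode}
On a conic neighbourhood of $Z_L^{\rm reg}$ in $\cX_L$, the family $\Omega_{z,\theta}$ extends to a smooth $L$-equivariant family of Schwartz functions $\Omega_{b,\theta}$ on $N_b$, all of the same parity in $S(\fm)$, such that
\[
q_\theta(b)\Omega_{b,\theta}=0,\qquad\ip{\Omega_{b,\theta},\Omega_{b,\bth}}=1,
\]
and $\Omega_{\rho b,\theta}(y)=\rho^{(\dim N_b)/4}\Omega_{b,\theta}(\rho^{1/2}y)$.
\end{lemma}

\begin{proof}
Identify $N_b$ with $N_z$. Then $K_\theta(b)$ is a quadratic polynomial in $(y,\partial_y)$ whose coefficients are close to those of \eqref{eq:K}, so it is globally elliptic in the sense of \cite[Chapter IV]{Shu}. It has one simple eigenvalue near $0$. The Riesz projection has range in the Schwartz space and depends smoothly on the parameters. Apply this projection to $\Omega_{z,\theta}$. The result has the same parity as $\Omega_{z,\theta}$, because $K_\theta(b)$ is even. But $q_\theta(b)$ is odd and commutes with $K_\theta(b)$, so it annihilates this one-dimensional eigenspace. The pairing of the vectors obtained for $\theta$ and $\bth$ is near $1$, and we divide by its square root. Every step respects the action of $L$ and the dilations.
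\end{proof}

\section{Product models and localization}

We now make precise the sense in which $Q_{L,\theta}$ models $Q_\theta$ on a patch. The later sections use only Lemma~\ref{lem:basic}, Propositions~\ref{prop:J} and \ref{prop:local}, and Corollary~\ref{cor:ext}.

\subsection{The basic estimate}
Define
\begin{align*}
\|u\|_*^2&=\|\nabla u\|^2+\|V^{1/2}u\|^2+\|\ip r^{1/2}u\|^2,\\
h_\theta(u,u')&=e^{-3\theta}\ip{\nabla u,\nabla u'}+e^{3\theta}\ip{Vu,u'}+\ip{Fu,u'}.
\end{align*}
For compactly supported invariant $u,u'$ of class $H^1$, \eqref{eq:susy} gives
\begin{gather}
h_\theta(u,u')-e^{-\theta}\la^2\ip{u,u'}=e^{-\theta}\ip{(Q_\theta-\la)u,(Q_\bth+\bar\la)u'},\label{eq:form}\\
|\la|\,\|u\|\le\|(Q_\theta-\la)u\|+C\|u\|_*.\label{eq:lam}
\end{gather}
In this section $\Lambda\ge1$, and $\la$ is any complex number with
\begin{equation}\label{eq:adm}
\re(e^{-\theta}\la^2)\le\Lambda.
\end{equation}
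The constants $C$ do not depend on $\la$ or $\Lambda$. Estimates stated for $\cD$ extend by density to compactly supported functions of class $H^1$.

\begin{lemma}\label{lem:basic}
For $u\in\cD$,
\[
\|u\|_*+|\la|\,\|u\|\le C\big(\|(Q_\theta-\la)u\|+\|(\Lambda+r)^{1/2}u\|\big).
\]
The last term may be omitted if $u$ is supported in a cone $\{V\ge c_0r^4\}$, $c_0>0$, and outside a ball whose radius depends on $c_0$ and $\Lambda$.
\end{lemma}

\begin{proof}
We have $\re h_\theta(u,u)\ge c\|u\|_*^2-C\|\ip r^{1/2}u\|^2$ with $c>0$. Take the real part of \eqref{eq:form} with $u'=u$, and use \eqref{eq:lam}. For the last statement, note that $\Lambda+r=o(V)$ at infinity in the cone.
\end{proof}

\subsection{The intertwining operator}
Fix a patch of large scale $\rho$, and a function $\zeta\in C_c^\infty([0,1))$ which equals $1$ near $0$. For $v\in\cH_L$ supported in $|b-\rho z_0|<\eta\rho$, let $J_\theta v$ be the invariant function whose restriction to the slice is
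\begin{equation}\label{eq:J}
\delta(b)^{-1/2}\zeta(|y|/\eta\rho)\,v(b)\otimes\Omega_{b,\theta}(y).
\end{equation}
Both $J_\theta$ and $J_\theta^*$ act fibrewise over $b$. Define $\cE_\theta$ by
\[
Q_\theta J_\theta=J_\theta Q_{L,\theta}+\cE_\theta .
\]

\begin{prop}\label{prop:J}
For smooth compactly supported $v$ as above, and $u\in\cD$ supported in the patch:
\begin{enumerate}
\item $\|J_\theta\|\le C$, $\|J_\bth^*J_\theta-1\|\le C\rho^{-3/2}$, and $\|\nabla J_\theta^*u\|\le C\|u\|_*$;
\item $\|\cE_\theta v\|\le C(\rho^{-1}\|v\|+\rho^{-3/2}\|\nabla v\|)$ and $\|\cE_\theta^*u\|\le C\rho^{-3/2}\|u\|_*$;
\item $\|J_\bth^*\cE_\theta v\|\le C(\rho^{-2}\|\ip xv\|+\rho^{-3/2}\|\nabla v\|)$.
\end{enumerate}
\end{prop}

\begin{proof}
Identify all the $N_b$ with $N=N_{z_0}$. Say that a function on the slice has \emph{size} $\rho^k$ if it has the form
\[
\delta(b)^{-1/2}\rho^{k+(\dim N)/4}\phi_\rho(b/\rho,\rho^{1/2}y),
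\]
where $\phi_\rho$ and its derivatives in the first variable are bounded in the Schwartz space of the second. Multiplication by such a function maps $L^2(db)$ to $L^2$ of the patch with norm $O(\rho^k)$. A factor $y$ lowers $k$ by $\frac12$, a derivative $\partial_y$ raises it by $\frac12$, and $\partial_b$ lowers it by $1$. The coefficient of $v$ in \eqref{eq:J} has size $1$, and terms containing $1-\zeta$ or derivatives of $\zeta$ have size $\rho^{-\infty}$. Together with \eqref{eq:measure} and differentiation under the integral sign, this proves (i).

Let $u=J_\theta v$. Extend \eqref{eq:J} off the slice, as a noninvariant function $f$, by setting $f(b,y)=f(b,P_by)$ for $y\in\fm\otimes\R^9$. On the slice, which is defined by $C_b^*y=0$, the difference $\nabla u-\nabla f$ is normal. Thus, if $\xi_k$ is an orthonormal basis of $\fm$ adapted to the root planes,
\[
\nabla u-\nabla f=\sum_k(C_b\xi_k+A_y\xi_k)\otimes u_k,\qquad u_k\in S.
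\]
Here $A_y\xi\in\cX_L$ is the $b$-gradient of $\ip{C_b\xi,y}$, and is linear in $y$. Since $f$ is constant along $\operatorname{Ran}C_b$, the equations $\cG(\xi_l)u=0$ read
\begin{equation}\label{eq:gauss}
\sum_k\ip{C_b\xi_l+[\xi_l,y],\,C_b\xi_k+A_y\xi_k}\,u_k=\sigma(\xi_l)f-\ip{[\xi_l,y],\nabla}f .
\end{equation}
The matrix on the left is $C_b^*C_b+O(\rho|y|)$. Its inverse is $\rho^{-2}$ times a smooth function of $(b/\rho,y/\rho)$. Using $q_\theta(b)\Omega_{b,\theta}=0$ we obtain, up to terms of size $\rho^{-\infty}$,
\begin{equation}\label{eq:E}
\begin{split}
\cE_\theta v={}&-ie^{-\theta}\sum_jc(e_j)v\otimes\partial_{b_j}\big(\delta^{-1/2}\Omega_{b,\theta}(P_by)\big)+e^{2\theta}W(y)f\\
&-ie^{-\theta}\sum_kc(C_b\xi_k+A_y\xi_k)u_k,
\end{split}
\end{equation}
where $e_j$ is an orthonormal basis of $\cX_L$. Therefore $\cE_\theta=\cE^0+\sum\cE^j\partial_{b_j}$, where $\cE^0$ has size $\rho^{-1}$ and the $\cE^j$, which come from the last term of \eqref{eq:gauss}, have size $\rho^{-3/2}$. This gives the first estimate in (ii). The second follows by differentiating $(\cE^j)^*u$ under the integral sign, since $\|u\|\le C\rho^{-1/2}\|u\|_*$.

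The operator $J_\bth^*\cE^0$ is multiplication by a matrix $a(b)$ with $\nabla a=O(\rho^{-2})$. For (iii) it is thus enough to show that $a(z)=O(\rho^{-5/2})$ for $z\in Z_L$. To this accuracy we may drop $A_y$, the terms involving $y$ on the left of \eqref{eq:gauss}, the $b$-derivatives on its right, and the correction in \eqref{eq:measure}. We may also drop every term which is odd in the generators from $\fm$. We take the three terms of \eqref{eq:E} in turn.

The covector $\ip{\nabla_b\Omega_{b,\theta}(P_by),\Omega_{z,\bth}}$ at $b=z$ is $L$-invariant, so it vanishes on $[\fl,\fl]\otimes\R^9$. It vanishes on $Z_L$ too. Indeed, $|P_by_\alpha|^2$ is stationary at $y_\alpha\in N_z$, the square of each Gaussian factor has integral $1$, and \eqref{eq:berry} holds. Hence only the derivative of $\delta^{-1/2}$ is left, and the first term contributes
\begin{equation}\label{eq:first}
ie^{-\theta}\sum_\alpha|\alpha(z)|^{-2}c(\alpha\otimes\alpha(z)).
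\end{equation}
The second term contributes nothing, since the Gaussian mean of $[y_i,y_j]$ is a linear combination of the brackets $[\xi_k,\xi_k]=0$.

In the third term, what remains is the sum over $\xi=\xi_k\in\fm_\alpha$ of
\[
-ie^{-\theta}|\alpha(z)|^{-2}c(C_z\xi)\cdot\tfrac12\sum_{l,m}\psi([\xi,\xi_l]_\fl\otimes\bs_m)\,\psi(\xi_l\otimes\bs_m),
\]
where $\bs_m$ is an orthonormal basis of $\R^{16}$; the last factor is the part of $\sigma(\xi)$ which is odd in the generators from $\fm$. Now $c(C_z\xi)=-\psi(I\xi\otimes\gamma(\alpha(z))\bs)$. Move this past the generator from $\fl$ and apply \eqref{eq:twopoint}. The imaginary part of \eqref{eq:twopoint} produces $[\xi,\xi]=0$, and the real part produces
\[
-\tfrac i2e^{-\theta}|\alpha(z)|^{-2}\psi\big([\xi,I\xi]\otimes\gamma(\alpha(z))\bs\big)
=-\tfrac i2e^{-\theta}|\alpha(z)|^{-2}c(\alpha\otimes\alpha(z)).
\]
There are two basis vectors in each $\fm_\alpha$, so the sum cancels \eqref{eq:first}.
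\end{proof}

\subsection{Transverse excitations}
We next show that the operator is strongly invertible on the complement of the zero mode.

\begin{lemma}\label{lem:gap}
If $\eta$ is sufficiently small and $\rho\ge\rho_0(\Lambda)$, then every $w\in\cD$ supported in the patch satisfies
\[
\|w\|_*+|\la|\,\|w\|\le C\big(\|(Q_\theta-\la)w\|+\rho^{1/2}\|J_\bth^*w\|\big).
\]
\end{lemma}

\begin{proof}
The constants in this proof are independent of $\eta$. Let $K=K_\theta(z_0)$, let $\pi$ be its Riesz projection at $0$, and put $\pi'=1-\pi$. Write $\|\phi\|_1^2=\|\nabla_y\phi\|^2+\|y\phi\|^2+\|\phi\|^2$. By Lemma~\ref{lem:osc}, the semigroup $e^{-tK}$ is holomorphic and $\|e^{-tK}\pi'\|$ decays exponentially. Hence
\[
M_0=\int_0^\infty(e^{-tK}\pi')^*e^{-tK}\pi'\,dt
\]
is a bounded nonnegative operator commuting with $L$. Since $\|e^{-tK^*}\phi\|_1\le Ct^{-1/2}\|\phi\|$ for $t\le1$, we also have $\|M_0\phi\|_1\le C\|\phi\|$. Integrating the derivative of $\|e^{-tK}\pi'\phi\|^2$ gives Lyapunov's identity
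\[
2\re\ip{K\phi,M_0\phi}=\|\pi'\phi\|^2 .
\]
On the other hand, $\re\ip{K\phi,\phi}\ge c\|\phi\|_1^2-C_0\|\phi\|^2$. So $M=1+4C_0M_0$ satisfies
\begin{equation}\label{eq:lyap}
\re\ip{K\phi,M\phi}\ge c\|\phi\|_1^2-2C_0\|\pi\phi\|^2 .
\end{equation}
From here on $M$ and $\pi$ denote the conjugates of these operators by the unitary dilation which takes $\rho K$ to $K_\theta(\rho z_0)$.

Use coordinates $(b,y)\in\cX_L\times N_{z_0}$ on the slice of the patch with $2\eta$ in place of $\eta$. With respect to the measure $\delta(\rho z_0)\,db\,dy$, define
\begin{align*}
h^0(w,w')&=e^{-3\theta}\ip{\nabla_bw,\nabla_bw'}+e^{3\theta}\ip{V(b)w,w'}+\ip{K_\theta(\rho z_0)w,w'},\\
\|w\|_0^2&=\|\nabla_bw\|^2+\|V(b)^{1/2}w\|^2+\|\nabla_yw\|^2+\rho^2\|yw\|^2+\rho\|w\|^2.
\end{align*}
We compare these with $h_\theta$ and $\|\cdot\|_*$. The two measures have ratio $1+O(\eta)$. The orbit directions and the coordinate directions split $\cX$ orthogonally up to $O(\eta)$, and the derivative of an invariant $w$ along a unit vector in an orbit direction $[\xi,X]$, $\xi\in\fm$, is $O(\rho^{-1}|w|)$. Also $F(b+y)-F(\rho z_0)=O(\eta\rho)$. Finally, separating the components of the commutators in $\fl$ and in $\fm$ gives
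\[
|V(b+y)-V(b)-V_{\rho z_0}(y)|\le C\eta\,\big(V(b)+\rho^2|y|^2\big).
\]
It follows that, for large $\rho$, the two norms are equivalent and
\[
|h_\theta(w,w')-h^0(w,w')|\le C\eta\,\|w\|_*\|w'\|_* .
\]

Let $w'$ be $Mw$, multiplied by a cutoff in $|y|<2\eta\rho$ which equals $1$ for $|y|\le\eta\rho$. This is an invariant function, and $\|w'\|_*\le C\|w\|_*$. As $h^0$ is local, $h^0(w,w')=h^0(w,Mw)$. The operator $M\ge1$ commutes with $\nabla_b$ and $V(b)$, so \eqref{eq:lyap} yields
\[
\re h_\theta(w,w')\ge(c-C\eta)\|w\|_*^2-C\rho\|\pi w\|^2 .
\]
Moreover $\ip{w,w'}$ is within $C\eta\|w\|^2$ of a number in $[0,C\|w\|^2]$, so
\[
\re\big(e^{-\theta}\la^2\ip{w,w'}\big)\le C(\Lambda+\eta|\la|^2)\|w\|^2 .
\]
Since $\|\Omega_{b,\bth}-\Omega_{\rho z_0,\bth}\|=O(\eta)$, we have $\|\pi w\|\le C\|J_\bth^*w\|+C\eta\|w\|$ for large $\rho$. Insert these three inequalities in \eqref{eq:form}, and use \eqref{eq:lam} and $\rho\|w\|^2\le C\|w\|_*^2$. The error terms are absorbed once $\eta$ and $\Lambda/\rho$ are small.
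\end{proof}

\subsection{Localization}
For each $z_0$ we now fix $\eta$ as in the lemma.

\begin{prop}\label{prop:local}
Let $u\in\cD$ be supported in a patch of scale $\rho\ge\rho_0(\Lambda)$, and put $v=J_\bth^*u$. Then
\[
\|(Q_{L,\theta}-\la)v\|+(\rho^{1/2}+|\la|)\|u-J_\theta v\|\le C\big(\|(Q_\theta-\la)u\|+\rho^{-1}\|u\|\big).
\]
\end{prop}

\begin{proof}
Put $f=(Q_\theta-\la)u$ and $w=u-J_\theta v$. Then
\[
(Q_{L,\theta}-\la)v=J_\bth^*f-\cE_\bth^*u,\qquad
(Q_\theta-\la)w=f-J_\theta(Q_{L,\theta}-\la)v-\cE_\theta v.
\]
By Proposition~\ref{prop:J} and Lemma~\ref{lem:basic},
\[
\|\cE_\bth^*u\|+\|\cE_\theta v\|\le C\rho^{-3/2}\|u\|_*\le C(\|f\|+\rho^{-1}\|u\|).
\]
Also $\|J_\bth^*w\|\le C\rho^{-3/2}\|u\|$. Now apply Lemma~\ref{lem:gap} to $w$.
\end{proof}

\begin{cor}\label{cor:ext}
Suppose that $0<m\le1+|\la|$, and that $\|(Q_{L,\theta}-\la)v\|\ge m\|v\|$ for all $L\ne G$ and $v\in\cD_L$. If $u\in\cD$ is supported in $r\ge\rho_1(\Lambda)$, then
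\[
m\|u\|\le C\big(\|(Q_\theta-\la)u\|+\|r^{-1}u\|\big).
\]
\end{cor}

\begin{proof}
Cover $\cC\cap\{r=1\}$ by finitely many patches of scale $1$. Their dilates by the powers of a number slightly larger than $1$, together with a cone $\{V>c_0r^4\}$, cover $\cX\setminus\{0\}$ with bounded overlap. Choose subordinate cutoffs with $\sum\chi^2=1$ and $\sum|\nabla\chi|^2\le Cr^{-2}$. Apply Proposition~\ref{prop:local} or Lemma~\ref{lem:basic} to each $\chi u$, square, and sum.
\end{proof}

\section{Complex scaling}

We now reduce Theorem~\ref{thm:main} to a statement about the spectrum of the scaled operators, whose proof is deferred to \S5. The reduction follows \cite[\S5]{MV}.

\subsection{Complex dilations}
To handle compactly supported functions we need, besides the dilations, their exterior versions \cite{BS}. Let $\theta$ range over an open rectangle centred at $0$ and relatively compact in $\cS$. For $R>0$ choose a smooth nondecreasing function $\nu(r)$ which vanishes for $r\le R$ and equals $1$ for large $r$, and for which $\kappa_0=\sup r\nu'(r)$ is small. For $R=0$ take $\nu\equiv1$. Put
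\[
\Phi(X)=e^{\nu(r)\theta}X,\qquad U_{\theta,R}f=(\det\Phi')^{1/2}f\circ\Phi .
\]
Then
\begin{equation}\label{eq:Phi}
\Phi'(X)=e^{\nu(r)\theta}(1+O(\kappa_0)).
\end{equation}
For real $\theta$, $U_{\theta,R}$ is unitary on $\cH$. The coefficients of $Q_{\theta,R}=U_{\theta,R}QU_{\theta,R}^{-1}$ extend holomorphically to the rectangle. This operator equals $Q_\theta$ outside a compact set, and everywhere if $R=0$. The square of its principal symbol is the scalar $e^{-2\nu\theta}|\xi|^2(1+O(\kappa_0))$, which has positive real part. So $Q_{\theta,R}-\la$ is elliptic with parameter $\la\in i\R$. As in \S2.1, $\cD$ is a core and $Q_{\theta,R}^*=Q_{\bth,R}$. We set $H_{\theta,R}=Q_{\theta,R}^2$.

\subsection{Analytic vectors}
Let $\cA$ be the space of invariant entire functions $\cX\otimes\C\to S$ which decrease faster than any power of $|X|$ in the cone $|\im X|\le\frac23|\re X|$. This cone contains $\Phi(\cX)$, so $U_{\theta,R}f\in\cH$ is holomorphic in $\theta$ for $f\in\cA$. The next proof is the usual Gaussian approximation, as in \cite{BT}, \cite{MV}.

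\begin{lemma}\label{lem:dense}
$U_{\theta,R}\cA$ is dense in $\cH$.
\end{lemma}

\begin{proof}
Let $d=\dim\cX$, and for $u\in\cD$ put
\[
f_t(X)=(\pi t)^{-d/2}\int e^{-(X-\Phi(Y))^2/t}(\det\Phi'(Y))^{1/2}u(Y)\,dY,
\]
where the square is complex bilinear. Then $f_t\in\cA$. Integrating \eqref{eq:Phi} along a segment, and using $|\im\theta|<\pi/6$, gives $\re(\Phi(X)-\Phi(Y))^2\ge c|X-Y|^2$. Thus, for $t\le1$, the functions $U_{\theta,R}f_t$ are dominated by a fixed Gaussian. They converge pointwise to $u$ as $t\to0$, by the substitution $Y=X+t^{1/2}Y'$ and the identity $\int e^{-(AY')^2}\det A\,dY'=\pi^{d/2}$ for $A=\Phi'(X)$.
\end{proof}

\subsection{The domain of continuation}
In view of \eqref{eq:product}, the subsystems should contribute to the spectrum of $H_\theta$ the set
\begin{equation}\label{eq:Sigma}
\Sigma_\theta=\bigcup_{L\ne G}\big(\spec H_\theta^L+e^{-2\theta}[0,\infty)\big).
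\end{equation}
The result we need says that the rest of the spectrum is discrete.

\begin{thm}\label{thm:spec}
\begin{enumerate}
\item If $\re(e^{-\theta}\la^2)\le0$ and $|\la|$ is large, then $Q_\theta-\la$ has an inverse of norm at most $C/|\la|$.
\item If $\la\in i\R$ is large, then $Q_{\theta,R}-\la$ is invertible, and the inverse is holomorphic in $\theta$.
\item The set $\C\setminus\Sigma_\theta$ is open and connected and contains all large negative numbers. On it, $(H_{\theta,R}-E)^{-1}$ is meromorphic, with poles of finite rank.
\end{enumerate}
\end{thm}

By (ii) and the resolvent identity, $(Q_\theta-\la)^{-1}$ is jointly holomorphic in $(\theta,\la)$ on the set where it exists, and this set is open.

\subsection{Continuation of the resolvent}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let each of $f,g$ either belong to $\cA$ or be supported in $r<R$; in the second case it is fixed by $U_{\theta,R}$. For real $\theta$ and large negative $E$, unitarity gives
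\begin{equation}\label{eq:ABC}
\ip{R(E)f,g}=\ip{(H_{\theta,R}-E)^{-1}U_{\theta,R}f,\,U_{\bth,R}g}.
\end{equation}
By Theorem~\ref{thm:spec}(ii) this persists for complex $\theta$. Take $\theta=i\beta$. By (iii) of that theorem, the right side is meromorphic on $\cY_\beta=\C\setminus\Sigma_\theta$, and so is $(H_{\theta,R}-E)^{-1}$ cut off on both sides to $r<R$. As $R$ is arbitrary, we obtain both continuations. By Lemma~\ref{lem:dense}, the poles of $(H_{\theta,R}-E)^{-1}$ and the ranks of its polar coefficients can be read off from \eqref{eq:ABC} with $f,g\in\cA$. So they do not depend on $R$, and the set of all poles is
\[
\cP_\beta=\spec H_\theta\setminus\Sigma_\theta .
\]

Let $S_\beta$ be the closed sector in the statement. Assume inductively that $\spec H^L_\theta\subset S_\beta$ for $L\ne G$. Then $\Sigma_\theta\subset S_\beta$. The identity \eqref{eq:ABC} extends to the connected set $\C\setminus S_\beta$, which contains the upper half-plane and on which the left side is holomorphic. Hence $\spec H_\theta\subset S_\beta$. The same induction, applied to \eqref{eq:Sigma}, gives $\Sigma_\theta=\cT_\beta+e^{-2i\beta}[0,\infty)$, with $\cT_\beta$ as in part (iii) of the statement. In particular $\Sigma_\theta\cap\R\subset\cT_\beta$.

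Finally, at a real point $E_0\in\cY_\beta$ the bound $\|R(E_0+i\epsilon)\|\le1/\epsilon$ allows at most a simple pole. By the spectral theorem the residue of \eqref{eq:ABC} is $-\ip{1_{\{E_0\}}(H)f,g}$. This identifies the real poles.
\end{proof}

Real translations of $\theta$ act by unitary equivalences, and $H_\bth-\bar E$ is invertible whenever $H_\theta-E$ is. So the proof also shows that, for every $\theta\in\cS$,
\begin{equation}\label{eq:sector}
\spec H_\theta\subset[0,\infty)+e^{-2\theta}[0,\infty).
\end{equation}

\section{The spectrum of the scaled operator}

We prove Theorem~\ref{thm:spec}, assuming it for all groups of smaller rank. In \cite{MV} the estimate for large spectral parameter follows from ellipticity alone. Here $F$ competes with $\la^2$ in the region $r\sim|\la|^2$, so that estimate is part of the induction, and the model operators must be treated first.

\medskip
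\noindent{\bf Step 1: The model operators}

\noindent Let $L\ne G$. The Fourier transform in $z$ turns \eqref{eq:product} into the family $e^{-\theta}c(p)+Q^L_\theta$, $p\in Z_L$. Choose $\mu$ with
\[
\mu^2=\la^2-e^{-2\theta}|p|^2 .
\]
Suppose that $Q_\theta^L-\mu$, and hence $Q_\theta^L+\mu$, has an inverse of norm at most $B$. Since the two summands anticommute,
\[
(e^{-\theta}c(p)+Q_\theta^L-\la)^{-1}=(e^{-\theta}c(p)+Q_\theta^L+\la)(Q^L_\theta-\mu)^{-1}(Q_\theta^L+\mu)^{-1},
\]
and so
\begin{equation}\label{eq:model}
\|(e^{-\theta}c(p)+Q_\theta^L-\la)^{-1}\|\le B+C(|p|+|\la|)B^2 .
\end{equation}

The vector $-e^{-2\theta}$ points into the interior of the half-plane $\re(e^{-\theta}E)\le0$, because $\re e^{-3\theta}>0$. If $\la^2$ lies in this half-plane, then so does $\mu^2$, and $|\mu|$ is comparable to $|\la|+|p|$. For large $|\la|$ the inductive hypothesis allows $B=C/|\mu|$. Hence $\la^2\notin\Sigma_\theta$, and the hypothesis of Corollary~\ref{cor:ext} holds with $m=c|\la|$.

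For arbitrary $\la$, we may still take $B=C/|p|$ when $|p|$ is large, locally uniformly in $\la$. If $\la^2\notin\Sigma_\theta$, the remaining values of $\mu$ form a compact subset of the resolvent set of $Q^L_\theta$. It follows that $\C\setminus\Sigma_\theta$ is open, and that the hypothesis of Corollary~\ref{cor:ext} holds there with some $m>0$. This set is connected: with any point $E$ it contains the ray $E-e^{-2\theta}[0,\infty)$, which eventually enters the distant part of the half-plane.

\medskip
\noindent{\bf Step 2: Large spectral parameter}

\noindent Take $\Lambda=1$, and let $\chi\in C_c^\infty(\cX)$ equal $1$ for $r\le\rho_1(1)$. For $\la$ as in (i) and $u\in\cD$, apply Corollary~\ref{cor:ext} to $(1-\chi)u$ and Lemma~\ref{lem:basic} to $\chi u$. This gives
\[
|\la|\,\|u\|\le C\big(\|(Q_\theta-\la)u\|+\|u\|\big),
\]
and the last term is absorbed for large $|\la|$. The adjoint $Q_\bth-\bar\la$ satisfies the same estimate, which proves (i). For $Q_{\theta,R}$ and $\la\in i\R$ the argument is the same, except that $\chi$ must equal $1$ wherever $Q_{\theta,R}\ne Q_\theta$, and $\chi u$ is estimated by ellipticity with parameter.

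It remains to show that $R_\theta=(Q_{\theta,R}-\la)^{-1}$ is holomorphic. Conjugation by $\ip r/(1+\epsilon\ip r)$ changes $Q_{\theta,R}$ by an operator which is bounded uniformly in $\epsilon>0$. So, for $|\la|$ large, $R_\theta$ preserves $\ip r^{-1}\cH$. If $f$ lies in this space and $u=R_{\theta_0}f$, then $\|u\|_*<\infty$, by Lemma~\ref{lem:basic} and local ellipticity. Thus $u$ lies in the domain of every $Q_{\theta,R}$, the vector $Q_{\theta,R}u$ is holomorphic in $\theta$, and
\[
R_\theta f-R_{\theta_0}f=-R_\theta(Q_{\theta,R}-Q_{\theta_0,R})u .
\]
As the $R_\theta$ are uniformly bounded, this shows first that they are strongly continuous, and then that $R_\theta f$ is complex differentiable. Such $f$ are dense, so (ii) follows.

\medskip
\noindent{\bf Step 3: The Fredholm property}

\noindent Fix $\la$ with $\la^2\notin\Sigma_\theta$, and choose $\Lambda$ so that \eqref{eq:adm} holds. Outside a sufficiently large ball the term $\|r^{-1}u\|$ in Corollary~\ref{cor:ext} is absorbed. Hence, for some $R_1$,
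\[
\|u\|\le C\big(\|(Q_{\theta,R}-\la)u\|+\|u\|_{L^2(r<R_1)}\big).
\]
By ellipticity, the last term is compact with respect to the graph norm. The adjoint satisfies the same estimate, so $Q_{\theta,R}-\la$ is Fredholm. By Step 1, each component of $\{\la:\la^2\notin\Sigma_\theta\}$ contains large imaginary numbers, and at these the operator is invertible. The analytic Fredholm theorem now gives (iii), because $0\in\Sigma_\theta$ and
\[
(H_{\theta,R}-\la^2)^{-1}=(Q_{\theta,R}-\la)^{-1}(Q_{\theta,R}+\la)^{-1}.
\]
This completes the proofs of Theorems~\ref{thm:spec} and \ref{thm:main}.

\section{The threshold at zero energy}

Our last task is to invert $Q_\theta-\la$ for small $\la$ away from the line $e^{-\theta}\R$. Fix $0<\kappa\le\frac12$ and put
\[
\Gamma_\theta=\{\la:|\im(e^\theta\la)|\ge\kappa|e^\theta\la|\},\qquad
\ell_\la=(\ip r^{-1}+|\la|)^{-1},\qquad\cK_\theta=\ker Q_\theta .
\]
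Note that $\Gamma_\theta$ contains $i\R$, and that $\ell_\la\le\min(\ip r,|\la|^{-1})$.

\begin{thm}\label{thm:low}
\begin{enumerate}
\item The space $\cK_\theta$ is finite-dimensional. Locally in $\theta$, it has a basis which is holomorphic with values in $\ip r^{-3}\cH$. The pairing of $\cK_\theta$ with $\cK_\bth$ is nondegenerate, so there is a projection $\Pi_\theta$ onto $\cK_\theta$ along $\cK_\bth^\perp$.
\item If $\la\in\Gamma_\theta$ is small, $s\in\{0,-1\}$, $u\in\Dom Q_\theta$ and $\Pi_\theta u=0$, then
\[
\|\ip r^su\|\le C\|\ip r^s\ell_\la(Q_\theta-\la)u\| .
\]
\item If $\la\in\Gamma_\theta$ is small and nonzero, then $Q_\theta-\la$ has an inverse of norm at most $C/|\la|$.
\end{enumerate}
\end{thm}

We assume this for all groups of smaller rank and prove it in four steps. In particular, (ii) with $s=-1$ and $\la=0$ provides, for $L\ne G$, the Hardy inequality
\begin{equation}\label{eq:hardy}
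\|\ip x^{-1}(1-\Pi^L_\theta)v\|\le C\|Q^L_\theta v\|.
\end{equation}

\medskip
\noindent{\bf Step 1: The model operators at small spectral parameter}

\noindent We claim that for $L\ne G$, $v\in\cD_L$ and small nonzero $\la\in\Gamma_\theta$,
\begin{equation}\label{eq:separate}
|\la|\,\|v\|+\|\nabla_zv\|+\|Q^L_\theta v\|\le C\|(Q_{L,\theta}-\la)v\|.
\end{equation}
In the notation of \S5 we have $(e^\theta\mu)^2=(e^\theta\la)^2-|p|^2$. So $\mu\in\Gamma_\theta$, and $|\mu|$ is comparable to $|\la|+|p|$. If $\mu$ is small, the inductive hypothesis (iii) allows $B=C/|\mu|$. If $\mu$ is bounded away from $0$ and $\la$ is small enough, then $\mu^2$ lies in a narrow sector about $-e^{-2\theta}(0,\infty)$. There the same bound follows from \eqref{eq:sector} and Theorem~\ref{thm:spec}(i). Thus the right side of \eqref{eq:model} is at most $C/(|\la|+|p|)$. This bounds the first two terms in \eqref{eq:separate}, and the third follows from \eqref{eq:product}. We have also shown that $\la^2\notin\Sigma_\theta$.

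\medskip
\noindent{\bf Step 2: Limits at large scale}

\noindent The following lemma describes approximate solutions which live at distance $\rho\to\infty$, with $\la=O(1/\rho)$.

\begin{lemma}\label{lem:blow}
Let $\rho_n\to\infty$, $\theta_n\to\theta\in\cS$ and $\rho_n\la_n\to\la$. Let $u_n\in H^1_{\rm loc}$ be invariant, and suppose that for every compact $A\subset\cX\setminus\{0\}$,
\[
\|u_n\|_{L^2(\rho_nA)}=O(1),\qquad\|(Q_{\theta_n}-\la_n)u_n\|_{L^2(\rho_nA)}=o(1/\rho_n).
\]
Suppose that the images of $|u_n|^2dX$ under $X\mapsto X/\rho_n$ converge vaguely to a measure $\mathsf m$ on $\cX\setminus\{0\}$. Then there are functions $\Psi_L:Z_L\setminus\{0\}\to S(\fz)\otimes\cK^L_\theta$, $L\ne G$, such that
\begin{enumerate}
\item $\int_A|\Psi_L|^2\le C\,\mathsf m(G\cdot A)$ for compact $A\subset Z_L\setminus\{0\}$;
\item $(e^{-\theta}D_z-\la)\Psi_L=0$ on $Z_L\setminus\{0\}$;
\item if all the $\Psi_L$ vanish, then $\mathsf m=0$.
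\end{enumerate}
\end{lemma}

\begin{proof}
We write $\rho$ for $\rho_n$, and $d=\dim Z_L$. Given $z_1\in Z_L^{\rm reg}$, take a patch centred at $z_1$ and a cutoff $\chi$ supported in it, equal to $1$ near $z_1$. Put $u_n'=\chi(\cdot/\rho)u_n$ and $v_n=J_{\bth_n}^*u_n'$. Then $\|Q_{\theta_n}u_n'\|=O(1/\rho)$. By Proposition~\ref{prop:local} and \eqref{eq:separate}, both used with the spectral parameter $i/\rho$,
\begin{equation}\label{eq:vn}
\|u_n'-J_{\theta_n}v_n\|\to0,\qquad\|\nabla_zv_n\|+\|Q^L_{\theta_n}v_n\|=O(1/\rho).
\end{equation}
The functions $\rho^{d/2}(\Pi_{\theta_n}^Lv_n)(\rho z)$ are therefore bounded in $H^1(Z_L)$, with supports in a fixed compact set. Their values lie in finite-dimensional spaces which converge. So a subsequence converges in $L^2$, and near $z_1$ we define $\Psi_L$ to be the limit.

For any fixed $\epsilon>0$, the regions $|x|>\epsilon\rho$ and $|y|>\epsilon\rho$ do not contribute to this limit. Since $\delta(b)$ and $\Omega_{b,\theta}$ do not depend on the patch, a diagonal subsequence defines $\Psi_L$ consistently on all of $Z_L^{\rm reg}$. The same observation proves (i) when $A$ is a small compact subset of $Z_L^{\rm reg}$, with the constant $\|\Pi_\theta^L\|^2\|\Omega_{z,\bth}\|^2$. By Lemma~\ref{lem:osc} this constant is independent of $z$. A $G$-orbit meets $\ft\otimes\R^9$ in at most one orbit of the Weyl group, so summing over small pieces gives (i) in general.

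For (ii), choose $\phi_n\in\cK^L_{\bth_n}$ converging to a given $\phi\in\cK^L_\bth$. By the inductive hypothesis and Lemma~\ref{lem:basic}, $\ip x\phi_n$ and $\nabla\phi_n$ are bounded in $L^2$. Let $g\in C_c^\infty(Z_L;S(\fz))$ be supported near $z_1$, let $\chi_1(x)$ be a radial cutoff with small support which equals $1$ near $0$, and set
\[
g_n=\rho^{-d/2}g(z/\rho)\otimes\chi_1(x/\rho)\phi_n(x).
\]
The function $J_{\bth_n}g_n$ is $O(\rho^{-\infty})$ outside the interior of the set where $\chi(\cdot/\rho)=1$. Hence
\begin{align*}
o(1/\rho)&=\ip{(Q_{\theta_n}-\la_n)u_n',J_{\bth_n}g_n}\\
&=\ip{v_n,(Q_{L,\bth_n}-\bar\la_n)g_n}+\ip{u_n',\cE_{\bth_n}g_n}.
\end{align*}
By \eqref{eq:vn} and Proposition~\ref{prop:J}(ii), the last term equals $\ip{v_n,J_{\theta_n}^*\cE_{\bth_n}g_n}+o(1/\rho)$. By part (iii) of that proposition it is $o(1/\rho)$. Also $Q^L_{\bth_n}g_n=o(1/\rho)$, as only the derivative of $\chi_1$ contributes. Multiplying by $\rho$ and passing to the limit gives
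\[
\ip{\Psi_L,(e^{-\bth}D_z-\bar\la)g\otimes\phi}=0.
\]
Since the pairing of $\cK^L_\theta$ with $\cK^L_\bth$ is nondegenerate, this proves (ii) on $Z_L^{\rm reg}$. The rest of $Z_L\setminus\{0\}$ has codimension at least $9$. A cutoff which removes its $\epsilon$-neighbourhood has a gradient of local $L^2$ norm $O(\epsilon^{7/2})$. As $\Psi_L$ is locally square integrable, the equation holds across this set.

For (iii), note first that $\mathsf m$ is supported in $\cC$, by the last part of Lemma~\ref{lem:basic}. If $\Psi_L=0$, then $\Pi^L_{\theta_n}v_n\to0$ in norm over a neighbourhood of $z/\rho=z_1$. By \eqref{eq:hardy} and \eqref{eq:vn}, the norm of $(1-\Pi^L_{\theta_n})v_n$ over $|x|<\epsilon\rho$ is at most $C\epsilon+o(1)$. Now use the first part of \eqref{eq:vn}, recall that $J_{\theta_n}$ acts fibrewise, and let $\epsilon\to0$. We find that $\mathsf m(G\cdot A)=0$ for a neighbourhood $A$ of $z_1$ in $Z_L^{\rm reg}$. Countably many such sets cover $\cC\setminus\{0\}$.
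\end{proof}

\medskip
\noindent{\bf Step 3: A weighted estimate with compact remainder}

\begin{prop}\label{prop:weighted}
There is an $R_0$ such that, for $|s|\le3$, small $\la\in\Gamma_\theta$, and $u\in H^1_{\rm loc}$ with $\ip r^{-3}u\in\cH$,
\[
\|\ip r^su\|\le C\big(\|\ip r^s\ell_\la(Q_\theta-\la)u\|+\|u\|_{L^2(r<R_0)}\big).
\]
\end{prop}

\begin{proof}
Let $A_0=\{r\le2\}$ and $A_j=\{2^j\le r\le2^{j+1}\}$ for $j\ge1$. Denote by $a_j$ and $b_j$ the norms of $u$ and of $\ell_\la(Q_\theta-\la)u$ over $A_j$. Fix $t$ with $3<t<7/2$. We claim that for every $\epsilon>0$ there is a $C_\epsilon$ such that, for all large $j$ and small $\la\in\Gamma_\theta$,
\begin{equation}\label{eq:annuli}
a_j\le\epsilon\sup_k2^{-t|k-j|}a_k+C_\epsilon\sup_k2^{-t|k-j|}b_k .
\end{equation}
If not, there are $j_n\to\infty$, $\theta_n\to\theta$, $\la_n\to0$ in $\Gamma_{\theta_n}$, and $u_n$, for which
\[
a_{j_n}=1,\qquad a_k\le\epsilon^{-1}2^{t|k-j_n|},\qquad b_k\le n^{-1}2^{t|k-j_n|}.
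\]
Put $\rho_n=2^{j_n}$. Suppose first that $\rho_n|\la_n|\to\infty$ along a subsequence. By \eqref{eq:separate}, Corollary~\ref{cor:ext} applies with $m=c|\la_n|$. Applied to $u_n$ cut off near $A_{j_n}$, it gives $|\la_n|\le o(|\la_n|)+C/\rho_n$, which is impossible.

We may thus assume that $\rho_n\la_n\to\la\in\Gamma_\theta$ and that Lemma~\ref{lem:blow} applies, with $\mathsf m\ne0$. Let $d=\dim Z_L\ge9$. The norm of $\Psi_L$ over $\{\tau\le|z|\le2\tau\}$ is at most $C\max(\tau,1/\tau)^t$. For small $\tau$, its $L^1$ norm over this set is therefore $O(\tau^{d/2-t})$, and $d/2-t>1$. So $\Psi_L$ is integrable near $0$, and cutting out a small ball shows that its equation holds on all of $Z_L$. It is also tempered. The symbol $e^{-\theta}c(p)-\la$ is invertible for every $p$ if $\la\ne0$, since then $e^\theta\la\notin\R$, and for every $p\ne0$ if $\la=0$. Hence $\Psi_L$ is a polynomial. The growth bound, with $t<d/2$, forces it to vanish. Thus $\mathsf m=0$, a contradiction which proves \eqref{eq:annuli}.

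For $M\ge1$, the weights $w_j=\min(2^{sj},M2^{-3j})$ satisfy $w_j\le2^{3|j-k|}w_k$, and $(w_ja_j)$ is square summable. Multiply \eqref{eq:annuli} by $w_j$, replace the suprema by sums, and apply Young's inequality. As $t>3$, the first term on the right is absorbed for small $\epsilon$, uniformly in $M$. Finally, let $M\to\infty$.
\end{proof}

\medskip
\noindent{\bf Step 4: The kernel}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
By Proposition~\ref{prop:weighted}, every solution of $Q_\theta u=0$ in $\ip r^3\cH$ lies in $\ip r^{-3}\cH$, and by local compactness these solutions form a finite-dimensional space. Since $\dim(\g\otimes\R^{16})$ is divisible by $8$, the module $S$ has a real structure for which all $\psi(v)$ are real. The antiunitary map $\Theta u(X)=\overline{u(-X)}$ commutes with $D$ and $W$, so it maps $\cK_\theta$ onto $\cK_\bth$.

Fix $\theta_0$, and let $m=\dim\cK_{\theta_0}=\dim\cK_{\bth_0}$. Choose $g_1,\dots,g_m\in\cD$ dual to a basis of $\cK_{\theta_0}$, and $h_1,\dots,h_m\in\cD$ dual to a basis of $\cK_{\bth_0}$. Put $Bu=\sum\ip{u,g_k}h_k$. The operator $Q_{\theta_0}+B$ is injective: pairing a relation $(Q_{\theta_0}+B)u=0$ with $\cK_{\bth_0}$ gives $\ip{u,g_k}=0$, so $u\in\cK_{\theta_0}$, and then $u=0$. It follows that
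\begin{equation}\label{eq:B}
\|\ip r^3u\|\le C\|\ip r^4(Q_\theta+B-\la)u\|,\qquad u\in\Dom Q_\theta,
\end{equation}
for $\theta$ near $\theta_0$ and small $\la\in i\R$. Indeed, a normalized sequence violating this has a subsequence which converges locally to an element of $\ker(Q_{\theta_0}+B)$, and the limit is nonzero by Proposition~\ref{prop:weighted}.

For nonzero $\la\in i\R$, the operator $Q_\theta-\la$ is invertible, by \eqref{eq:sector}. Its finite rank perturbation $Q_\theta+B-\la$ is injective by \eqref{eq:B}, so it too is invertible, with inverse holomorphic in $\theta$. By \eqref{eq:B}, the holomorphic functions $\theta\mapsto(Q_\theta+B-\la)^{-1}h_k$ are bounded in $\ip r^{-3}\cH$. Taking weak limits as $\la\to0$, by Montel's theorem, we obtain holomorphic functions $u_k(\theta)$ with
\[
(Q_\theta+B)u_k(\theta)=h_k.
\]
They are linearly independent. By injectivity, every $u\in\cK_\theta$ equals $\sum\ip{u,g_k}u_k(\theta)$. When $\theta-\theta_0$ is real we have $\dim\cK_\theta=m$, by unitary equivalence. So for such $\theta$ all the $u_k(\theta)$ lie in $\cK_\theta$, that is, $Bu_k(\theta)=h_k$. This identity continues analytically. Hence the $u_k(\theta)$ are a basis of $\cK_\theta$ for all $\theta$ near $\theta_0$.

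The pairing in (i) degenerates exactly at the zeros of the holomorphic function $\det\ip{u_k(\theta),\Theta u_l(\theta)}$. The set of such $\theta$ is invariant under real translations, so it has no isolated points, and is therefore open as well as closed. It does not contain $0$, so it is empty. This proves (i).

If (ii) fails, there are $\theta_n\to\theta$, $\la_n\to0$ and $u_n\in\ker\Pi_{\theta_n}$ for which the left side equals $1$ and the norm on the right tends to $0$. A subsequence converges weakly in $\ip r^{-s}\cH$, and locally in norm, to a solution of $Q_\theta u=0$. By Proposition~\ref{prop:weighted}, $u\ne0$ and $u\in\cK_\theta$. By the continuity and decay of the bases in (i), $u$ is orthogonal to $\cK_\bth$. This contradicts (i).

Finally, $Q_\theta\Pi_\theta=0$, and $\Pi_\theta Q_\theta=0$ on the domain. So (ii) with $s=0$ gives $|\la|\,\|u\|\le C\|(Q_\theta-\la)u\|$ for all $u\in\Dom Q_\theta$. The same holds for the adjoint, and (iii) follows.
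\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
By taking adjoints, it suffices to treat $-\alpha<\arg E\le\pi$. Choose $\theta=i\beta$ with $\max(\alpha,0)<2\beta<\pi/3$. If $\kappa$ is small, all such $E$ have the form $\la^2$ with $\la\in\Gamma_\theta$. For small $E\ne0$, Step 1 shows that $E\in\cY_\beta$, and Theorem~\ref{thm:low}(iii) shows that $E\notin\cP_\beta$. Thus the continuation is holomorphic there, and by Theorem~\ref{thm:main}(ii) there are no small positive eigenvalues. Moreover,
\[
(H_\theta-\la^2)^{-1}=-\la^{-2}\Pi_\theta+(Q_\theta-\la)^{-1}(Q_\theta+\la)^{-1}(1-\Pi_\theta).
\]
By Theorem~\ref{thm:low}(ii), with $s=0$ and then $s=-1$, the last term is uniformly bounded from $\ip r^{-1}\cH$ to $\ip r\cH$. So \eqref{eq:ABC} gives $\ip{R(E)f,g}=-a/E+O(1)$ for $f,g\in\cA$ and some constant $a$. Letting $E\to0$ along the negative axis and using the spectral theorem, we find that $a=\ip{\Pi f,g}$.
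\end{proof}

For $\SU(2)$ we have $\cT_\beta=\{0\}$, so the resolvent is meromorphic on the whole sector $-\pi/3<\arg E<7\pi/3$. By Theorem~\ref{thm:zero} it has only finitely many poles in each bounded part of a closed subsector. In particular there are finitely many eigenvalues below any given energy, although by \cite{OA2} there are infinitely many in all.

We have not proved that any of the poles lie off the real axis, though this is what the physical picture predicts. We also expect that poles never accumulate at the positive thresholds. Proving this by the method of this section would require a finer version of Proposition~\ref{prop:J}, since at such a threshold the critical size of an error term is $r^{-2}$ rather than $r^{-1}$. Finally, our compactness arguments give no information on how $E_N$ depends on $N$, which would be needed for the limit $N\to\infty$.

\end{document}
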